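\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{{\rm e}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}

\title[Multiplicative functions in every residue class]{Bombieri--Vinogradov for multiplicative functions, in every residue class, to moduli $x^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Granville and Shao showed that, once a few exceptional characters are allowed for, the functions in a wide class of bounded multiplicative functions are equidistributed in every reduced residue class to almost all moduli up to $x^{1/2-\delta}$. Their extension to larger moduli, like its later refinements, needs one fixed residue. We keep the maximum over residue classes, and prove that for moduli of size up to $x^{1/2+\delta}$ the total error is $O(\delta^c x)$, uniformly for $\delta\geq 1/\log x$. Equidistribution in all reduced classes therefore holds for almost all moduli up to $x^{1/2+o(1)}$, with a power of $\log x$ saved up to $x^{1/2}\exp((\log x)^{1-\varepsilon})$. We also show that a bound $o(x)$ for any fixed $\delta>0$ would imply a sharp estimate of arithmetic Kakeya type.
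\end{abstract}

\maketitle

\section{Carrying the Bombieri--Vinogradov Theorem for multiplicative functions past $x^{1/2}$}

The irregularity of an arithmetic function $f$ in a reduced residue class $a \md q$ is measured by
\[
\Delta(f,x;q,a):=\sum_{\substack{n\leq x\\ n\equiv a \md q}}f(n)-\frac1{\varphi(q)}\sum_{\substack{n\leq x\\ (n,q)=1}}f(n).
\]
Write $q\sim Q$ for $Q<q\leq 2Q$. If $|f|\leq1$ and $Q\leq x$, then the sum of $\max_{(a,q)=1}|\Delta(f,x;q,a)|$ over $q\sim Q$ is trivially $O(x)$. A bound $o(x)$ says that, for almost all $q\sim Q$, the function $f$ is equidistributed in all of the reduced classes mod $q$ at once.

Let $\mathcal C$ be the class of multiplicative $f$ whose Dirichlet series $F$ satisfies $-F'/F(s)=\sum\Lambda_f(n)n^{-s}$ with $|\Lambda_f(n)|\leq\Lambda(n)$. Its members are $1$-bounded, and they include the M\"obius function and every $1$-bounded completely multiplicative function. The \emph{$1$-Siegel--Walfisz criterion} asks that $\Delta(f,X;q,a)\ll X/\log X$ for all $X\geq2$ and $(a,q)=1$. Granville and Shao \cite[Corollary 1.1]{GS} proved that if $f\in\mathcal C$ satisfies this criterion and $\delta,\varepsilon>0$ are fixed, then
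\begin{equation}\label{GS}
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(f,x;q,a)|\ll\frac{x}{(\log x)^{1-\varepsilon}}\qquad\text{for } Q\leq x^{1/2-\delta}.
\end{equation}
Their method stops giving information a little before $Q=x^{1/2}$. For the M\"obius function, so does a direct use of the Generalized Riemann Hypothesis. We will go past this point without giving up the maximum over $a$.

\begin{corollary}\label{cor:main}
There is an absolute constant $c>0$ with the following property. Suppose that $f\in\mathcal C$ satisfies the $1$-Siegel--Walfisz criterion. If $1/\log x\leq\delta\leq\frac12$ and $1\leq Q\leq x^{1/2+\delta}$, then
\[
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta(f,x;q,a)|\ll\delta^{c}x .
\]
The implied constant depends only on the one in the criterion.
\end{corollary}

Thus the sum is $o(x)$ whenever $Q\leq x^{1/2+o(1)}$, and it is $\ll x/(\log x)^{c\varepsilon}$ whenever $Q\leq x^{1/2}\exp((\log x)^{1-\varepsilon})$, for fixed $0<\varepsilon<1$. The result also has content a fixed power beyond $x^{1/2}$. Given $\varepsilon>0$ there is a $\delta>0$ such that, for large $x$ and $Q\leq x^{1/2+\delta}$, all but $\varepsilon Q$ of the moduli $q\sim Q$ satisfy $|\Delta(f,x;q,a)|\leq\varepsilon x/q$ for every $a$ coprime to $q$.

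\subsection{Allowing for exceptional characters}
As in \cite{GS}, no Siegel--Walfisz hypothesis is needed if the main term is chosen to suit $f$. Put $S_f(X,\chi):=\sum_{n\leq X}f(n)\overline\chi(n)$. List the primitive characters $\psi_j \md{r_j}$ with $r_j\leq\log x$, including the trivial one, in decreasing order of $\sup_{x^{1/2}<X\leq x}|S_f(X,\psi_j)|/X$. When $r_j\mid q$ let $\chi_j$ be the character mod $q$ induced by $\psi_j$, and set
\[
\Delta_k(f,x;q,a):=\sum_{\substack{n\leq x\\ n\equiv a\md q}}f(n)-\frac1{\varphi(q)}\sum_{\substack{j\leq k\\ r_j\mid q}}\chi_j(a)S_f(x,\chi_j).
\]
The main theorem of Granville and Shao \cite[Theorem 1.2]{GS} is that \eqref{GS} holds for every $f\in\mathcal C$ if $\Delta$ is replaced by $\Delta_k$ with $k=\lfloor1/\varepsilon^2\rfloor$. Our main result extends its range.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Fix $k\geq1$. If $f\in\mathcal C$, $1/\log x\leq\delta\leq\frac12$ and $1\leq Q\leq x^{1/2+\delta}$, then
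\[
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta_k(f,x;q,a)|\ll_k\delta^{c}x .
\]
\end{theorem}

Our value of $c$ is very small, so for $Q\leq x^{1/2-\delta}$ the bound in \cite{GS} remains the better one. Apart from textbook facts, the only results that we import are the two just quoted, and we need them only for $Q\leq x^{2/5}$.

\subsection{Earlier work on large moduli}
More is known if one fixed integer $a$ is used for all the moduli. Building on Green \cite{Gr}, Granville and Shao \cite[Theorem 1.8]{GS} then reach $Q\leq x^{20/39-\delta}$. Fouvry and Radziwi\l\l\ \cite{FR} reach $x^{17/33-\delta}$, under a Siegel--Walfisz hypothesis on the values $f(p)$. The exponent in their estimate for unbalanced convolutions has recently been raised to $14/27$ by Dong, Robles and Zeindler \cite{DRZ}, and to $207/389$ by Pascadi \cite{Pa}. For $f$ supported on smooth numbers, Drappeau, Granville and Shao \cite{DGS} have the exponent $3/5$. These results rest on estimates for Kloosterman fractions, or for sums of Kloosterman sums, which do not allow $a$ to vary freely with $q$. They neither imply Theorem \ref{thm:main} nor follow from it.

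The shape of our bound, which saves a power of $\delta$, is that of a theorem of Bombieri, Friedlander and Iwaniec \cite{BFI3} on primes in a fixed class. The work closest to ours is that of Maynard \cite{Ma}, who obtained such a bound for primes with the maximum over $a$, for moduli with a conveniently sized factor. In his main bilinear estimate \cite[Proposition 5.1]{Ma} both variables exceed $x^{2/5}$. A positive proportion of the integers up to $x$ have no such factorization, and so for a general multiplicative function we need an estimate in which one variable is very short.

\subsection{A bilinear estimate with varying residue classes}
Throughout the paper $\eta_0>0$ is a sufficiently small absolute constant, and
\begin{equation}\label{par}
(\log x)^{-1/8}\leq\eta\leq\eta_0,\qquad y:=x^{\eta^3},\qquad z:=y^{10}.
\end{equation}
An integer is \emph{$z$-smooth} if all of its prime factors are $\leq z$, and \emph{$z$-rough} if none of them is. For $d\mid q$ we compare the classes $a\md q$ and $a\md d$ by means of
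\[
E(g;q,d,a):=\sum_{\substack{n\leq x\\ n\equiv a\md q}}g(n)-\frac dq\sum_{\substack{n\leq x\\ n\equiv a\md d}}g(n).
\]

\begin{theorem}\label{thm:bil}
Assume \eqref{par} and let $N\leq x^{1/200}$. Let $\alpha$ and $\beta$ be $1$-bounded arithmetic functions, with $\beta$ supported on integers $n\sim N$ that have at least two prime factors $>x^\eta$. Let $\mathcal Q$ be a set of moduli, each given with a factorization $q=d\ell$ in which $(d,\ell)=1$, $\ell$ is $z$-rough, and
\begin{equation}\label{window}
y\leq \frac Nd\leq\frac{y^6x}{q^2}.
\end{equation}
Then
\[
\sum_{q\in\mathcal Q}\max_{(a,q)=1}|E(\alpha*\beta;q,d,a)|\ll\frac x{y^{1/3}}.
\]
\end{theorem}

The proof begins with the dispersion method, keeping the factor $d$ of the modulus outside the square as in \cite{BFI1,Zh,Ma}. Because $d$ is almost as large as $N$, we then need only a small saving in sums over $\ell,\ell'$ of
\[
\e\Big(\frac{b_\ell\,\overline{\ell'}}{\ell}+\frac{b'_{\ell'}\,\overline{n'\ell}}{\ell'}\Big),
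\]
on average over $n'\sim N$. However, we know nothing about the numerators $b_\ell$ and $b'_{\ell'}$. The main new step is to take the fourth power of the sum over $\ell'$ and then to sum over \emph{all} values of $b_\ell$. This loses almost nothing, and it leaves $n'$ as a free variable in a Kloosterman sum. That sum is extremely short compared with its modulus, but Karatsuba's method \cite{Ka} applies to it.

To use Theorem \ref{thm:bil} we need a divisor of $n$ that is just a little larger than a divisor of $q$. No one choice of sizes works for most pairs $(q,n)$. We adapt the method of Maier and Tenenbaum \cite{MT} to show that, for almost every pair, some choice does.

\subsection{An obstacle to going further}
One would like the bound $o(x)$ for some fixed $\delta>0$, and ideally for every $\delta<\frac12$. We have not been able to prove this, and it would have a purely combinatorial consequence. Let $K(x,Q)$ be the least size of a set that contains, for each $q\sim Q$, all the integers in $[1,2x]$ from some residue class mod $q$.

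\begin{proposition}\label{prop:kak}
Fix $k\geq1$. Let $x$ be a large integer, $x^{1/2}\leq Q\leq x/\log x$ and $(\log x)^{-1/2}\leq\theta\leq\frac14$. If $K(x,Q)\leq x^{1-2\theta}$, then there is a completely multiplicative $f$, taking only the values $0$ and $1$, for which
\[
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta_k(f,x;q,a)|\gg\theta x.
\]
The hypothesis on $K(x,Q)$ holds with $\theta=1/(30\log\log x)$ if $Q\geq x^{1-1/(20\log\log x)}$.
\end{proposition}

So a bound $o(x)$ at $Q=x^{1/2+\delta}$, uniform in $f\in\mathcal C$, would give $K(x,Q)=x^{1-o(1)}$. This is a sharp estimate of arithmetic Kakeya type; see \cite{GR} for this circle of problems, which goes back to Bourgain and to Katz and Tao. Two progressions with distinct prime moduli $q\sim Q$ meet at most once in $[1,2x]$, so $K(x,Q)\gg x^{1-2\delta}$. We do not know a better exponent for small $\delta$.

\subsection*{Notation}
Following \cite{GS} we write $q=q_sq_r$, where $q_s$ is $z$-smooth and $q_r$ is $z$-rough. The letter $p$ always denotes a prime, and $\e(t)=e^{2\pi it}$. A bar over an integer denotes its inverse to the modulus indicated by the context. We often use that \eqref{par} forces $x$ to be large, that $y\geq\exp((\log x)^{5/8})$ dominates any fixed power of $\log x$, and that
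\begin{equation}\label{small}
\exp(\eta^{-4})\leq y^{1/100}.
\end{equation}
In particular a non-zero integer of size at most $x^2$ has at most $2^{\eta^{-3}/5}\leq y$ positive $z$-rough divisors.

\section{Comparing a modulus with its smooth part}

Granville and Shao obtain their theorem by comparing the class $a\md q$ with the class $a\md{q_s}$; see \cite[Theorem 4.2]{GS}. We do the same, with a much larger smoothness parameter.

\begin{theorem}\label{thm:key}
There is an absolute constant $c_1>0$ for which the following holds. Assume \eqref{par}, and let $x^{2/5}\leq Q\leq\frac12(xy)^{1/2}$. For every $1$-bounded multiplicative function $f$,
\[
\sum_{q\sim Q}\max_{(a,q)=1}|E(f;q,q_s,a)|\ll\eta^{c_1}x.
\]
\end{theorem}

The proof will be completed in section \ref{sec:assemble}.

\begin{proof}[Deduction of Theorem \ref{thm:main} and Corollary \ref{cor:main} from Theorem \ref{thm:key}]
Let $\Delta^*(q,a)$ stand for $\Delta_k(f,x;q,a)$ or for $\Delta(f,x;q,a)$, as appropriate. In both cases $\Delta^*(q,a)\ll x/q$ for $q\leq2x$, so we may assume that $\delta$ is sufficiently small. We apply the results of \cite{GS} quoted above with $\varepsilon=k^{-1/2}$ for $\Delta_k$ when $k\geq2$, and with $\varepsilon=0.72$ otherwise. They give
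\begin{equation}\label{GS2}
\sum_{q\sim Q'}\max_{(a,q)=1}|\Delta^*(q,a)|\ll\frac x{(\log x)^{0.28}}\qquad\text{for }1\leq Q'\leq x^{2/5}.
\end{equation}
We may therefore also assume that $Q\geq x^{2/5}$. Take $\eta=\delta^{1/8}$. Then \eqref{par} holds and $4Q^2\leq x^{1+4\delta}\leq xy$, so Theorem \ref{thm:key} applies.

The characters in the main term have conductors $\leq\log x<z$, and such a conductor divides $q$ if and only if it divides $q_s$. If $\chi\md q$ and $\chi'\md{q_s}$ are induced by the same character, then
\[
\frac{S_f(x,\chi)}{\varphi(q)}-\frac{S_f(x,\chi')}{q_r\varphi(q_s)}\ll\frac x{\varphi(q)}\sum_{p\mid q_r}\frac1p\ll\frac{x\log x}{\varphi(q)z}.
\]
Hence
\[
\Delta^*(q,a)=E(f;q,q_s,a)+\frac1{q_r}\Delta^*(q_s,a)+O\Big(\frac{x\log x}{\varphi(q)z}\Big).
\]
Take the maximum over $a$ and sum over $q\sim Q$. The first and last terms contribute $O(\eta^{c_1}x)$.

Since $\sum_{q\sim Q}\log q_s\ll Q\log z$, we have
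\begin{equation}\label{bigsmooth}
\#\{q\sim Q:\ q_s>x^\eta\}\ll\eta^2Q,
\end{equation}
and these moduli contribute $O(\eta^2x)$ to the middle term. For each $u\leq x^\eta$, the upper bound sieve shows that the sum of $1/q_r$ over $q\sim Q$ with $q_s=u$ is $\ll1/\log z$. By \eqref{GS2} the other moduli therefore contribute
\[
\ll\frac1{\log z}\sum_{u\leq x^\eta}\max_{(a,u)=1}|\Delta^*(u,a)|\ll\frac{\eta\log x}{\log z}\cdot\frac x{(\log x)^{0.28}}\ll\frac x{(\log x)^{0.03}}\leq\delta^{0.03}x.
\]
The results follow with $c=\min\{c_1/8,\,0.03\}$.
\end{proof}

\section{Very short Kloosterman sums}

The next lemma is proved by Karatsuba's method \cite{Ka}; see also \cite{BG}. We discard a sparse set of moduli, so that the divisor bound is enough to count solutions of the relevant congruence. Averaging over the modulus is used in a similar way in \cite{FS}.

\begin{lemma}\label{lem:kl}
Assume \eqref{par} and let $N\leq x^{1/200}$. There are an arithmetic function $\nu\geq0$ and a set $\mathcal E$ of positive integers with the following properties.
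\begin{enumerate}
\item[(i)] $\nu(n)\geq1$ if $n\sim N$ has two prime factors $>x^\eta$, and $\sum_n\nu(n)\ll N(\log x)^2$.
\item[(ii)] $\sum_{r\in\mathcal E}1/r\ll x^{-1/4}$.
\item[(iii)] If $x\leq r\leq x^{5/2}$, $r\notin\mathcal E$, $(b,r)=1$ and $r\mid R$, then
\[
\sum_{(n,R)=1}\nu(n)\,\e\Big(\frac{b\overline n}r\Big)\ll\frac{N(\log x)^2}{y^{41}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P,P_1,P_2$ run over the powers of $2$ in $[x^\eta/2,2N]$. Define $\nu(n)$ to be the number of ways of writing $n=n_0p_1p_2$ with $p_1\sim P_1$, $p_2\sim P_2$ and $n_0\leq2N/(P_1P_2)$, for some $P_1,P_2$. Then (i) is clear.

Given $P$, let $k$ be the least integer with $P^k\geq x^2$, so that $k\leq3/\eta$. To each $2k$-tuple of primes $p_i\sim P$ attach the integer
\[
A=p_1\cdots p_{2k}\Big(\frac1{p_1}+\dots+\frac1{p_k}-\frac1{p_{k+1}}-\dots-\frac1{p_{2k}}\Big),\qquad |A|\leq x^5.
\]
Let $J_P(r)$ be the number of tuples with $r\mid A$, and $J^*_P(r)$ the number of these with $A\neq0$. As $k<P$, we have $A=0$ only if the last $k$ primes are a permutation of the first $k$. This happens for at most $k!P^k\leq P^{2k}x^{-5/3}$ tuples. Moreover the divisor bound gives $\sum_rJ_P^*(r)\leq P^{2k}x^{o(1)}$.

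Let $\mathcal E$ be the set of $r\geq x$ such that $J^*_P(r)>P^{2k}r^{-2/3}$ for some $P$. Then $\sum_{r\in\mathcal E}r^{-2/3}\leq x^{o(1)}$, which implies (ii). For $r$ as in (iii) and every $P$ we have
\begin{equation}\label{J}
J_P(r)\leq2P^{2k}r^{-2/3}.
\end{equation}

Now fix $P_1,P_2$, with associated exponents $k_1,k_2$, and fix $n_0$ coprime to $R$. Put $b'=b\overline{n_0}$, and let $T$ be the sum of $\e(b'\overline{p_1p_2}/r)$ over the primes $p_1\sim P_1$, $p_2\sim P_2$ that do not divide $R$. Let $\rho(v)$ count the $k_2$-tuples of such primes $p_2$ whose inverses add up to $v\md r$. By H\"older's inequality there are complex numbers $\vartheta(p_1)$ of modulus $1$ such that
\[
|T|^{k_2}\leq P_1^{k_2-1}\sum_{v\md r}\rho(v)\Big|\sum_{p_1}\vartheta(p_1)\,\e\Big(\frac{b'v\overline{p_1}}r\Big)\Big|.
\]
Here $\sum_v\rho(v)\leq P_2^{k_2}$ and $\sum_v\rho(v)^2\leq J_{P_2}(r)$. By orthogonality, the $2k_1$-th powers of the absolute values on the right add up to at most $rJ_{P_1}(r)$. A second use of H\"older's inequality, followed by \eqref{J}, gives
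\[
\Big(\frac{|T|}{P_1P_2}\Big)^{2k_1k_2}\leq r\cdot\frac{J_{P_1}(r)}{P_1^{2k_1}}\cdot\frac{J_{P_2}(r)}{P_2^{2k_2}}\leq4r^{-1/3}.
\]
Hence $|T|\leq2P_1P_2x^{-\eta^2/54}\leq2P_1P_2y^{-41}$, as $\eta_0$ is small. Summing over $n_0,P_1,P_2$ proves (iii).
\end{proof}

\section{The bilinear estimate; the proof of Theorem \ref{thm:bil}}

\subsection{Setting up the dispersion}
We may discard the moduli with $\ell=1$, for which $E$ vanishes. By \eqref{window}, every $q\in\mathcal Q$ is at most $x^{1/2}y^{5/2}\leq x^{0.51}$. Split the moduli and the support of $\alpha$ into $O((\log x)^3)$ dyadic cases $d\sim D$, $\ell\sim L$, $m\sim M$, with $MN\leq x$. A case with $MN<x/y$ contributes $\ll MN+NDL\ll x/y$, as we see by counting the $m$ for each $q$ and $n$. In any other non-empty case, \eqref{window} gives
\begin{equation}\label{sizes}
x/y\leq MN\leq x,\qquad yD\leq N,\qquad DL^2\leq y^7M.
\end{equation}

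We remove the condition $mn\leq x$ by Perron's formula at $\lfloor x\rfloor+\frac12$, on the line $\mathrm{Re}(s)=1/\log x$, truncated at height $x^4$. The total error is $O(1)$. The integral costs a factor $O(\log x)$, and replaces $\alpha(m),\beta(n)$ by $\alpha(m)m^{-s},\beta(n)n^{-s}$, which satisfy the same hypotheses. It therefore suffices to prove that
\begin{equation}\label{Sigma}
\sum_{d,\ell}\xi_{d,\ell}\sum_{m\sim M}\sum_{n\sim N}\alpha(m)\beta(n)\1_{mn\equiv a\md d}\Big(\1_{mn\equiv a\md\ell}-\frac1\ell\Big)\ll\frac{x\log x}{y^{1/2}}.
\end{equation}
Here $|\xi_{d,\ell}|\leq1$, the integer $a=a_{d,\ell}$ is coprime to $d\ell$ but otherwise arbitrary, and the pairs $d\sim D$, $\ell\sim L$ always run over our given factorizations.

The terms with $(n,\ell)>1$ arise only from the $-1/\ell$. As $\ell$ is $z$-rough, they contribute $\ll MN(\log x)/z$. To the other terms we apply the Cauchy--Schwarz inequality in $d$ and $m$. Fix a smooth, compactly supported $V\geq\1_{[1,2]}$, and write $a'=a_{d,\ell'}$. The square of the remaining sum is then $\ll DM\cdot W$, where
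\[
W:=\sum_d\sum_{\ell,\ell'}\xi_{d,\ell}\overline{\xi_{d,\ell'}}\sum_{\substack{(n,d\ell)=(n',d\ell')=1\\ an'\equiv a'n\md d}}\beta(n)\overline{\beta(n')}\,F
\]
and
\[
F:=\sum_{m\equiv a'\overline{n'}\md d}V\Big(\frac mM\Big)\Big(\1_{m\equiv a\overline n\md\ell}-\frac1\ell\Big)\Big(\1_{m\equiv a'\overline{n'}\md{\ell'}}-\frac1{\ell'}\Big).
\]
So \eqref{Sigma} will follow once we show that
\begin{equation}\label{W}
W\ll\frac{MN^2(\log x)^2}{Dy}.
\end{equation}

\subsection{Cofactors with a common prime}
Suppose that $g=(\ell,\ell')>1$, so that $g>z$. Multiplying out and estimating trivially,
\[
F\ll\frac M{DL^2}+1+\frac{Mg}{DL^2}\1_{an'\equiv a'n\md g}.
\]
For each $d$ and $g$ there are $\ll L^2/g^2$ pairs $\ell,\ell'$. For each of these there are $\ll N^2/D$ pairs $n,n'$, and $\ll N(N/(Dg)+1)$ of them satisfy the extra congruence mod $g$, because $(d,g)=1$. The contribution to $W$ is therefore
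\[
\ll D\sum_{z<g\leq2L}\frac{L^2}{g^2}\Big(\frac{N^2}D\Big(\frac M{DL^2}+1\Big)+\frac{MNg}{DL^2}\Big)\ll\frac{MN^2}{Dz}+\frac{L^2N^2}z+MN\log x.
\]
By \eqref{sizes} and the choice $z=y^{10}$, this is acceptable for \eqref{W}.

\subsection{Poisson summation}
Now suppose that $(\ell,\ell')=1$, and let $\widehat V(t)=\int V(u)\e(-tu)\,du$. Poisson summation and the Chinese Remainder Theorem give
\begin{equation}\label{Poisson}
F=\frac M{d\ell\ell'}\sum_{\substack{h\in\mathbb Z\\ \ell\nmid h,\ \ell'\nmid h}}\widehat V\Big(\frac{hM}{d\ell\ell'}\Big)\,\e\Big(\frac{ha'\,\overline{n'\ell\ell'}}d+\frac{ha\,\overline{nd\ell'}}\ell+\frac{ha'\,\overline{n'd\ell}}{\ell'}\Big).
\end{equation}
Note that $h=0$ does not occur. Put $H:=yDL^2/M\leq y^8$. Since $\widehat V(t)\ll|t|^{-10}$, the terms with $|h|>H$ contribute $O(y^{-9})$ to $F$, and so $\ll L^2N^2y^{-9}\leq MN^2/(Dy^2)$ to $W$.

This finishes the proof if $H<1$. Otherwise \eqref{sizes} gives $L^2\geq M/(yD)\geq x/(yN^2)$, so that
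\begin{equation}\label{L}
x^{0.49}\leq L\leq x^{0.51}.
\end{equation}
Fix $d$, and fix $h$ with $0<|h|\leq H$. Since $|h|<z$, it is coprime to $\ell\ell'$. Let $W(d,h)$ be the corresponding part of $W$. There are $O(Dy^8)$ pairs $d,h$, so it is enough to show that
\begin{equation}\label{Wdh}
W(d,h)\ll\frac{MN^2(\log x)^2}{D^2y^{10}}.
\end{equation}

\subsection{Eliminating the residue classes}
Partition the values of $\ell'$ into at most $d^2\leq x^{1/100}$ sets $\mathcal L$, according to the residues of $\ell'$ and of $a'=a_{d,\ell'}$ mod $d$. Once $\mathcal L$, $\ell$ and $n'$ are given, the congruence $an'\equiv a'n\md d$ leaves $O(N/D)$ values of $n$, and they are the same for all $\ell'\in\mathcal L$. The first fraction in the exponential in \eqref{Poisson} is constant, mod $1$, for $\ell'\in\mathcal L$. The second has the form $b\overline{\ell'}/\ell$, with $b$ independent of $\ell'$. As $|\beta(n')|\leq\nu(n')$ by Lemma \ref{lem:kl}(i), we deduce that
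\begin{equation}\label{WU}
W(d,h)\ll\frac M{DL^2}\cdot\frac ND\sum_{\mathcal L}U(\mathcal L),\qquad U(\mathcal L):=\sum_\ell\sum_{n'}\nu(n')\max_{b\md\ell}|T(\ell,n',b)|,
\end{equation}
where
\[
T(\ell,n',b):=\sum_{\substack{\ell'\in\mathcal L\\ (\ell',\ell n')=1}}\gamma(\ell,\ell')\,\e\Big(\frac{b\overline{\ell'}}\ell+\frac{ha_{d,\ell'}\,\overline{n'd\ell}}{\ell'}\Big)
\]
and $\gamma(\ell,\ell'):=\overline{\xi_{d,\ell'}}\,(L/\ell')\,\widehat V(hM/(d\ell\ell'))\ll1$. It is important that $\gamma$ does not depend on $n'$.

By H\"older's inequality,
\[
U(\mathcal L)^4\ll\big(LN(\log x)^2\big)^3\sum_\ell\sum_{n'}\nu(n')\sum_{b\md\ell}|T(\ell,n',b)|^4.
\]
Expand the fourth power as a sum over $\ell_1,\dots,\ell_4\in\mathcal L$, and put
\[
R:=\ell_1\ell_2\ell_3\ell_4,\qquad\Phi:=R\Big(\frac1{\ell_1}+\frac1{\ell_2}-\frac1{\ell_3}-\frac1{\ell_4}\Big).
\]
The sum over $b$ equals $\ell$ if $\ell\mid\Phi$, and vanishes otherwise. Bringing the sum over $n'$ inside, we obtain
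\begin{equation}\label{U4}
U(\mathcal L)^4\ll\big(LN(\log x)^2\big)^3L\sum_{\ell_1,\dots,\ell_4\in\mathcal L}\ \sum_{\substack{\ell\mid\Phi\\ (\ell,R)=1}}\Big|\sum_{(n',R)=1}\nu(n')\,\e\Big(\overline{n'}\sum_{i=1}^4\frac{b_i}{\ell_i}\Big)\Big|.
\end{equation}
Here $\ell\sim L$ is still $z$-rough, $\overline{n'}$ is taken mod $R$, and $b_i\equiv\pm ha_{d,\ell_i}\overline{d\ell}\md{\ell_i}$ is coprime to $\ell_i$.

Call a quadruple \emph{degenerate} if $\Phi=0$, or if the squarefull part of $R$ exceeds $x^{1/2}$, or if $R$ has a divisor in $\mathcal E$. If $\Phi=0$ and $1/\ell_3+1/\ell_4=u/v$ in lowest terms, then $(u\ell_1-v)(u\ell_2-v)=v^2$. So there are at most $L^2x^{o(1)}$ such quadruples, each with $O(L)$ values of $\ell$. By Lemma \ref{lem:kl}(ii) and the standard count of squarefull numbers, only $O(L^4x^{-1/4})$ integers $R\leq16L^4$ satisfy one of the other two conditions. Each arises from at most $x^{o(1)}$ quadruples, and if $\Phi\neq0$ then there are at most $x^{o(1)}$ values of $\ell$. By \eqref{L}, the degenerate quadruples therefore account for $O(L^4x^{-1/5})$ terms in \eqref{U4}. For these we bound the sum over $n'$ trivially.

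For any other quadruple there are at most $y$ values of $\ell$, since $0<|\Phi|\leq x^2$. Write $\sum b_i/\ell_i=b_0/r$ in lowest terms. Then $r\mid R$, so $r\notin\mathcal E$. Every prime that divides $R$ exactly once also divides $r$, and so \eqref{L} gives
\[
x\leq R/x^{1/2}\leq r\leq R\leq x^{5/2}.
\]
Hence Lemma \ref{lem:kl}(iii) applies to the sum over $n'$. Altogether we have shown that
\[
U(\mathcal L)^4\ll\big(LN(\log x)^2\big)^4\big(|\mathcal L|^4y^{-40}+L^4x^{-1/5}\big).
\]
We take fourth roots and sum over the sets $\mathcal L$ to get
\[
\sum_{\mathcal L}U(\mathcal L)\ll L^2N(\log x)^2\big(y^{-10}+x^{1/100-1/20}\big)\ll\frac{L^2N(\log x)^2}{y^{10}}.
\]
Inserting this in \eqref{WU} gives \eqref{Wdh}, and Theorem \ref{thm:bil} follows. \qed

\section{Matching a divisor of $n$ with a divisor of $q$}

In this section and the next, $Q$ is as in Theorem \ref{thm:key}. Put $Z:=x^{\sqrt\eta}$, and let $n^\flat$ be the largest divisor of $n$ whose prime factors all lie in $(z,Z]$. We call a pair $(q,n)$, with $q\sim Q$ and $n\leq x$, \emph{matched} if $q^\flat$ and $n^\flat$ are squarefree, $n^\flat\leq x^{1/400}$, and there are divisors $n_1\mid n^\flat$ and $q_1\mid q^\flat$ such that, with $u=q_s$,
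\begin{equation}\label{match}
n_1\text{ has two prime factors}>x^{2\eta}\qquad\text{and}\qquad y^2\leq\frac{n_1}{uq_1}\leq y^4.
\end{equation}

\begin{proposition}\label{prop:match}
There is an absolute constant $c_1>0$ with the following property. For each $q\sim Q$ let $(a_q,q)=1$, and let $r=r(q)$ be either $q$ or $q_s$. Then
\[
\sum_{q\sim Q}\frac rq\,\#\{n\leq x:\ n\equiv a_q\md r,\ (q,n)\text{ is not matched}\}\ll\eta^{c_1}x.
\]
\end{proposition}

Only an upper bound is claimed, so the sieve reduces this to a statement about a random model. Let $\mathbf A$ and $\mathbf B$ be independent random squarefree integers, each formed by including every prime $p\in(z,Z]$ independently with probability $1/p$.

\begin{lemma}\label{lem:model}
There is an absolute constant $c_2>0$ with the following property. For any given $u\in[1,x^\eta]$, with probability $1-O(\eta^{c_2})$ there exist $n_1\mid\mathbf A$ and $q_1\mid\mathbf B$ that satisfy \eqref{match}.
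\end{lemma}

\begin{proof}[Deduction of Proposition \ref{prop:match} from Lemma \ref{lem:model}]
Each $q$ contributes $O(x/Q)$. There are $O(Q/z)$ moduli for which $q^\flat$ is not squarefree. There are $O(\eta^{1/2}Q)$ with $q^\flat>x^{1/10}$, since $\sum_{q\sim Q}\log q^\flat\ll Q\log Z$. We discard these moduli, along with those counted in \eqref{bigsmooth}.

Next, since $r\leq x^{0.51}$ and $(a_q,r)=1$, we have
\begin{equation}\label{sqf}
\#\{n\leq x:\ n\equiv a_q\md r,\ n^\flat\text{ not squarefree}\}\leq\sum_{z<p\leq Z}\Big(\frac x{rp^2}+1\Big)\ll\frac x{rz}.
\end{equation}
In the same way, the sum of $\log n^\flat$ over the other $n\leq x$ in this class is $\ll(x/r)\log Z$, so $O(\eta^{1/2}x/r)$ of them have $n^\flat>x^{1/400}$. We discard these $n$ as well.

Sort the remaining pairs by the values $u=q_s$, $B=q^\flat$ and $A=n^\flat$, and let
\[
\Pi:=\prod_{z<p\leq Z}\Big(1-\frac1p\Big)\asymp\frac{\log z}{\log Z}.
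\]
Both $Q/(uB)$ and $x/(rA)$ exceed $x^{1/5}\geq Z$, so we may apply the upper bound sieve. The number of $q$ with given $u$ and $B$ is $\ll Q/(uB\log Z)\ll Q\Pi/(uB\log z)$. For each such $q$, the number of $n\equiv a_q\md r$ with given $A$ is
\[
\ll\frac x{rA}\prod_{\substack{z<p\leq Z\\ p\nmid r}}\Big(1-\frac1p\Big)\ll\frac{x\Pi}{rA}.
\]
Now $\Pi/A\leq\Pi/\varphi(A)=\PP(\mathbf A=A)$, and likewise for $B$. By Lemma \ref{lem:model}, the remaining unmatched pairs therefore contribute
\[
\ll\frac x{\log z}\sum_{u\ z\text{-smooth}}\frac{\eta^{c_2}}u\ll\eta^{c_2}x.
\]
This proves the proposition with $c_1=\min\{c_2,\frac12\}$.
\end{proof}

The rest of this section is devoted to Lemma \ref{lem:model}. We follow the plan of Maier and Tenenbaum \cite{MT}; compare also \cite{EFG}. Fourier analysis shows that the ratios built from the primes below a given scale are well spread, and a few primes from the next scales then have a fair chance of completing a match. To save a power of $\eta$ we need to know that, with very high probability, this chance is offered at most scales.

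\subsection{The spread of the ratios}
Put $\lambda(v):=\log v/\log y$ and $J:=\lfloor\frac52\log(1/\eta)\rfloor$, which we may take to be large. For $4\leq j\leq J$ let $\mathcal P_j$ be the block of primes with $e^{j-1}<\lambda(p)\leq e^j$. These primes lie in $(z,Z]$. Let $\mathbf C_j$ be the multiset of primes from $\mathcal P_j$ in the factorization of $\mathbf{AB}$, and let $\mathbf C_j$ be empty for $j\leq3$.

Let $\mathcal D_j$ be the set of values $\lambda(n_1/q_1)$, where $n_1\mid\mathbf A$ and $q_1\mid\mathbf B$ are composed of primes from $\mathcal P_4\cup\dots\cup\mathcal P_j$. Choosing such $n_1$ and $q_1$ uniformly defines a probability measure $\mu_j$ on $\mathcal D_j$, and
\[
|\widehat\mu_j(t)|^2=\prod_{i\leq j}\prod_{p\in\mathbf C_i}\cos^2(\pi t\lambda(p)).
\]
For $4\leq j\leq J$ and $1\leq h\leq j$ define
\[
\Omega(j,h):=\sum_{j-h<i\leq j}|\mathbf C_i|,\qquad I(j,h):=e^j\int_{e^{h-j-1}}^{e^{h-j}}\prod_{j-h<i\leq j}\prod_{p\in\mathbf C_i}\cos^2(\pi t\lambda(p))\,dt.
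\]
Then $I(j,h)\leq e^h$, and
\begin{equation}\label{energy}
e^j\int_0^1|\widehat\mu_j(t)|^2\,dt\leq1+\sum_{h=1}^jI(j,h).
\end{equation}
Call the interval $(j-h,j]$ \emph{bad} if $\Omega(j,h)>6h$ or $I(j,h)>e^{-h/50}$. We claim that
\begin{equation}\label{bad}
\PP\big((j-h,j]\text{ is bad}\big)\leq C_0e^{-h/50}
\end{equation}
for an absolute constant $C_0$.

The primes involved are those with $X<\lambda(p)\leq e^j$, where $X=e^{\max\{j-h,3\}}$, and their reciprocals add up to $h+O(1)$. In the range of integration we have $1/(eX)\leq t\leq1$. So the prime number theorem and partial summation give
\[
\sum_{X<\lambda(p)\leq e^j}\frac{\cos(2\pi t\lambda(p))}p=\int_X^{e^j}\frac{\cos(2\pi tv)}v\,dv+O(1)=O(1).
\]
Write $\Omega=\Omega(j,h)$ and $I=I(j,h)$. By independence and the identity $2\cos^2v-1=\cos2v$,
\begin{equation}\label{mom}
\E\,2^\Omega I=e^j\int_{e^{h-j-1}}^{e^{h-j}}\prod_{X<\lambda(p)\leq e^j}\Big(1+\frac{\cos(2\pi t\lambda(p))}p\Big)^2dt\ll e^h.
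\end{equation}
Similarly $\E\,\rho^\Omega\ll_\rho e^{2(\rho-1)h}$ for each $\rho>0$. Markov's inequality with $\rho=e$ gives $\PP(\Omega>6h)\ll e^{-2h}$. With $\rho=0.85$ it gives $\PP(\Omega<1.7h)\ll e^{-h/50}$, because $0.3+1.7\log0.85>0.02$. Finally $1.7\log2>1.17$, so \eqref{mom} shows that the probability that $\Omega\geq1.7h$ and $I>e^{-h/50}$ is $\ll e^{-0.15h}$. This proves \eqref{bad}.

\subsection{Most scales are regular}
Fix an integer $h_0\geq1$ for which $\sum_{h\geq h_0}C_0e^{-h/100}\leq\frac1{4000}$. Call $j\in[4,J]$ \emph{regular} if none of the intervals $(j-h,j]$ with $h_0\leq h\leq j$ is bad, and let $Y$ be the number of irregular $j$.

Take the largest irregular $j$, together with a bad interval $(j-h,j]$ of length $h\geq h_0$. Then take the largest irregular $j'\leq j-h$, and continue in this way. We obtain disjoint bad intervals of total length at least $Y$. Disjoint intervals are bad independently of one another. Summing over all possible families of intervals and using \eqref{bad}, we find that
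\[
\E\,e^{Y/100}\leq\Big(1+\sum_{h\geq h_0}C_0e^{-h/100}\Big)^J\leq e^{J/4000},
\]
and so
\begin{equation}\label{Y}
\PP(Y>J/20)\leq e^{-J/4000}.
\end{equation}

Suppose that $j\geq h_0$ is regular. Then $|\mathbf C_{j-h+1}|\leq6\max\{h,h_0\}$ for $1\leq h\leq j$, so $\mathcal D_j\subset[-C_1e^j,C_1e^j]$ for an absolute constant $C_1\geq1$. Also the right-hand side of \eqref{energy} is $O(1)$. The Fej\'er kernel $\big(\sin(\pi v/2)/(\pi v/2)\big)^2$ is $\gg1$ on $[-1,1]$, and its Fourier transform is bounded and supported in $[-\frac12,\frac12]$. Hence
\[
\sum_{m\in\mathbb Z}\mu_j([m,m+1))^2\ll\int_0^1|\widehat\mu_j(t)|^2\,dt\ll e^{-j}.
\]
By the Cauchy--Schwarz inequality, $\mathcal D_j$ meets $\gg e^j$ of the intervals $[m,m+1)$. Therefore
\begin{equation}\label{spread}
\mathcal D_j+[-1,1]\ \text{ contains $\gg e^j$ disjoint intervals of length }1.
\end{equation}

\subsection{Completing a match; the proof of Lemma \ref{lem:model}}
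Fix an integer $G$ with $e^{G-2}\geq C_1+2$, and consider the $j$ with $0.85J\leq j\leq J-G$. There are at least $J/10$ of them, and they satisfy $j\geq h_0$ and $e^j\geq2\eta^{-2}+3$. Thus $e^j\geq\lambda(u)+3$, and the primes in the blocks above $\mathcal P_j$ exceed $x^{2\eta}$. Say that $j$ \emph{succeeds} if \eqref{match} can be satisfied using only primes from $\mathcal P_4\cup\dots\cup\mathcal P_{j+G}$.

Condition on the prime factors of $\mathbf A$ and of $\mathbf B$ in the blocks up to $\mathcal P_j$. This determines $\mathcal D_j$ and whether $j$ is regular; suppose that it is. With probability $\gg1$, the integer $\mathbf A$ has prime factors $p_1\in\mathcal P_{j+G-2}$ and $p_2\in\mathcal P_{j+G-1}$. Given such an $\mathbf A$, choose $p_1,p_2$ and put $\Lambda:=\lambda(p_1p_2/u)-3$. Then $e^{j+G-2}<\Lambda\leq(1+e)e^{j+G-2}$, and so
\[
\Lambda+\mathcal D_j+[-1,1]\subset(e^j,e^{j+G}].
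\]
If $\mathbf B$ has a prime factor $p_3$ with $\lambda(p_3)$ in the set on the left, then $j$ succeeds: we take the corresponding element $\lambda(n_1/q_1)$ of $\mathcal D_j$, and use the divisors $n_1p_1p_2$ and $q_1p_3$. By Mertens' theorem, the primes with $\lambda(p)$ in a given unit interval inside $(e^j,e^{j+G}]$ have reciprocal sum $\gg e^{-j}$. So, by \eqref{spread}, the suitable primes $p_3$ have reciprocal sum $\gg1$. It follows that a regular $j$ succeeds with conditional probability at least $c_3$, for some absolute $c_3\in(0,1)$.

Let $w_j=1$ if $j$ is irregular, $w_j=(1-c_3)^{-1}$ if $j$ is regular and does not succeed, and $w_j=0$ otherwise. Then $w_j$ is determined by the blocks up to $\mathcal P_{j+G}$, and its conditional expectation given the blocks up to $\mathcal P_j$ is at most $1$. So the product of the $w_j$, over the $j$ in our range that lie in one residue class mod $G$, has expectation at most $1$. If $Y\leq J/20$ then some class contains at least $J/(20G)$ regular $j$. By \eqref{Y} and Markov's inequality, the probability that no $j$ succeeds is at most
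\[
e^{-J/4000}+G(1-c_3)^{J/(20G)}\ll\eta^{c_2}
\]
for a suitable $c_2>0$. \qed

\section{Assembling the proof of Theorem \ref{thm:key}}\label{sec:assemble}

For each $q\sim Q$ choose a class $a_q$ at which the maximum is attained. The divisors in \eqref{match} depend on $q$ and $n$ jointly, and our first task is to separate these variables.

Put $y_0:=y^{\eta^3}=x^{\eta^6}$. If $n^\flat$ is squarefree, let the \emph{type} $\mathbf t(n)$ be the vector whose $i$-th entry $t_i(n)$ is the number of prime factors of $n^\flat$ in $(y_0^i,y_0^{i+1}]$. Partition the $n\leq x$ with $n^\flat$ squarefree into sets $\mathcal N$ according to $\mathbf t(n)$. Partition the $q\sim Q$ with $q^\flat$ squarefree into sets $\mathcal Q$ according to $\mathbf t(q)$ and $\lfloor\log q_s/\log y_0\rfloor$. An integer up to $x$ has at most $\eta^{-3}/10$ prime factors $>z$. So, by \eqref{small}, the number of boxes $\mathcal Q\times\mathcal N$ is at most
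\[
(\eta^{-6}+2)^{\eta^{-3}/5+1}\leq y^{1/100}.
\]

Call a box \emph{good} if it contains a matched pair. A pair $(q,n)$ that lies in no good box is not matched. By Proposition \ref{prop:match}, such pairs contribute $O(\eta^{c_1}x)$ to $\sum_q|E(f;q,q_s,a_q)|$. It therefore suffices to show that each good box satisfies
\begin{equation}\label{box}
\sum_{q\in\mathcal Q}|E(f\1_{\mathcal N};q,q_s,a_q)|\ll\frac{x\log x}{y^{1/3}}.
\end{equation}

Fix a matched pair $(\tilde q,\tilde n)$ in the box, with divisors $\tilde q_1,\tilde n_1$ as in \eqref{match}. For each $q\in\mathcal Q$ choose $q_1\mid q^\flat$ of the same type as $\tilde q_1$, and set $d=q_sq_1$ and $\ell=q/d$. Then $(d,\ell)=1$ and $\ell$ is $z$-rough. Define functions $\alpha$ and $\beta$, supported on integers $m$ with $m^\flat$ squarefree, by
\[
\alpha(m):=f(m)\1_{\mathbf t(m)=\mathbf t(\tilde n)-\mathbf t(\tilde n_1)},\qquad\beta(m):=f(m)\1_{m=m^\flat}\1_{\mathbf t(m)=\mathbf t(\tilde n_1)}.
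\]
If $n\leq x$ and $n^\flat$ is squarefree then, since $f$ is multiplicative,
\[
(\alpha*\beta)(n)=Cf(n)\1_{\mathcal N}(n),\qquad\text{where } C:=\prod_i\binom{t_i(\tilde n)}{t_i(\tilde n_1)}\geq1.
\]
For the other $n\leq x$ we have $|(\alpha*\beta)(n)|\leq y$, and by \eqref{sqf} they contribute $O(xy/z)$ in total. So it is enough to prove \eqref{box} with $\alpha*\beta$ in place of $f\1_{\mathcal N}$.

Every integer in the support of $\beta$ is within a factor $y^{1/10}$ of $\tilde n_1$, and has two prime factors $>x^{2\eta}/y_0>x^\eta$. Every $d$ is within a factor $y^{1/10}y_0$ of $\tilde q_s\tilde q_1$. Split $\beta$ into $O(\log x)$ non-zero dyadic pieces $\beta_N$. For each piece and each $q\in\mathcal Q$, \eqref{match} shows that
\[
N\leq x^{1/200}\qquad\text{and}\qquad y\leq N/d\leq y^5.
\]
With $g=\alpha*\beta_N$, we use the identity
\[
E(g;q,q_s,a)=E(g;q,d,a)+\frac dq\,E(g;d,q_s,a).
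\]
Since $q^2\leq xy$, the factorizations $q=d\ell$ satisfy \eqref{window}. By Theorem \ref{thm:bil} the first term therefore contributes $O(x/y^{1/3})$ in all.

In the second term, $q_s$ is the $z$-smooth part of $d$, and each value of $d$ occurs with total weight at most $\sum_{q\sim Q,\ d\mid q}d/q\ll1$. We apply Theorem \ref{thm:bil} again, this time to the moduli $d$ with the factorizations $d=q_s\cdot q_1$. Condition \eqref{window} holds because $N/q_s\geq N/d\geq y$ and $Nd^2\leq N^3\leq x$. So the second term also contributes $O(x/y^{1/3})$. Summing over $N$ gives \eqref{box}, which completes the proof of Theorem \ref{thm:key}. \qed

\section{Examples from small unions of progressions}

\subsection{Biasing the large primes; the first part of Proposition \ref{prop:kak}}
As in the examples of \cite[section 8]{GS}, we alter $f$ only at very large primes. Let $U$ be a set with $|U|\leq x^{1-2\theta}$ that contains, for each $q\sim Q$, every $n\leq2x$ with $n\equiv a_q\md q$. Let $\mathcal M$ be the set of $n\leq x$ that have a prime factor $>x^{1-\theta}$. For an integer $0\leq t<x$, let $B_q(t)$ be the number of $n\in\mathcal M$ with $(n,q)=1$ and $n\equiv a_q-t\md q$.

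Each coprime pair $q,n$ is counted for $\gg x/Q$ values of $t$, and each $n\leq x$ is coprime to $\gg Q\varphi(n)/n$ of the moduli. Hence
\[
\frac1x\sum_{0\leq t<x}\ \sum_{q\sim Q}B_q(t)\gg\sum_{n\in\mathcal M}\frac{\varphi(n)}n\gg\sum_{m\leq x^\theta/2}\frac{\varphi(m)}m\cdot\frac x{m\log x}\gg\theta x.
\]
Fix a value of $t$ with $\sum_qB_q(t)\gg\theta x$. Let $\mathcal P$ be the set of primes $p>x^{1-\theta}$ that divide some $n\leq x$ with $n+t\in U$. Then $|\mathcal P|\leq|U|$, so $\sum_{p\in\mathcal P}1/p\leq x^{-\theta}$. Define the completely multiplicative function $f$ by $f(p)=0$ for $p\in\mathcal P$, and $f(p)=1$ otherwise.

For every $X$, we have $f(n)=1$ for all but at most $Xx^{-\theta}$ integers $n\leq X$. The partial sums of a non-principal character mod $q$ of conductor $\leq\log x$ are at most $\tau(q)\log x$ in size. It follows that $\psi_1$ is the trivial character, and that the main term in $\Delta_k(f,x;q,a)$ is $x/q+O(x^{1-\theta}/\varphi(q))$. On the other hand, if $B_q(t)>0$ then the class $a_q-t\md q$ is reduced, and the sum of $f(n)$ over $n\leq x$ in this class is $x/q-B_q(t)+O(1)$. Therefore
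\[
\sum_{q\sim Q}\max_{(a,q)=1}|\Delta_k(f,x;q,a)|\geq\sum_{q\sim Q}B_q(t)-O(Q+x^{1-\theta})\gg\theta x.
\]

\subsection{A small union; the second part of Proposition \ref{prop:kak}}
We borrow a construction of Green and Ruzsa \cite[section 5]{GR}. Let $W$ be the product of the odd primes up to $\frac12\log x$. Then $W\leq Q$, and $W$ has $\omega(W)\geq\log x/(3\log\log x)$ prime factors. Choose $a_q\equiv q^2\md W$ with $0\leq a_q<W$. If $n=a_q+jq\in[1,2x]$, then $0\leq j\leq2x/Q$ and
\[
4n+j^2\equiv(2q+j)^2\md W.
\]
For each $j$ this confines $n$ to at most $\prod_{p\mid W}\frac{p+1}2\leq(2/3)^{\omega(W)}W$ residue classes mod $W$, which do not depend on $q$. Hence $K(x,Q)\ll(x^2/Q)(2/3)^{\omega(W)}$. Since $\frac13\log\frac32-\frac1{20}>\frac1{15}$, we conclude that $K(x,Q)\leq x^{1-1/(15\log\log x)}$ for large $x$, as claimed. \qed

\end{document}
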